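\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,hyperref}

\newcommand{\Ht}{\widetilde{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\x}{\mathsf{x}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\ev}{\mathsf{ev}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\soc}{soc}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
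\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Plane curve singularities and the nabla operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{DILRV}, D'Adderio, Iraci, Le Borgne, Romero and Vanden Wyngaerd show that a symmetric function built from Macdonald eigenoperators becomes, at $t=1$, a count over finite fields. We prove a counting theorem in which both Macdonald parameters survive. For every plane curve germ over a finite field with geometrically irreducible branches, reduced or not, we express the generating function of its ideals through the nabla operator and the elliptic Hall algebra. This proves the conjectured superpolynomial formula for Hilbert schemes of plane curve singularities, extends it to branches coloured by partitions, and gives the Oblomkov--Rasmussen--Shende conjecture for all torus knots.
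\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\emph{Tiered trees} \cite{DGGS} count absolutely indecomposable representations of certain quivers \cite{GLR}. D'Adderio, Iraci, Le Borgne, Romero and Vanden Wyngaerd \cite{DILRV} proved that the enumerator of fully tiered trees is $\Theta_{e_{1^{n-1}}}e_1|_{t=1}$. They did so by matching it with the logarithm of the generating series of the Rogers--Szeg\H{o} functions $\Ht_{(n)}$, whose coefficients are counts over a finite field. The parameter $t$ is lost on the way, and they ask what it should record. The specialisation $t=1$ has since been studied further in \cite{IR,HT}, and Theta operators have been related to the elliptic Hall algebra in \cite{DIIP}.

The same loss occurs in a much larger family. The function $\Ht_{(n)}$ is the constant term in $t$ of $\nabla e_1^n$, the symmetric function that the elliptic Hall algebra attaches to $n$ lines through a point. There is such a function for every \emph{plane curve singularity}, and its hook coefficients form the \emph{superpolynomial} of the link of the singularity \cite{GN,CD}. Kivinen and Tsai \cite{KTs} proved that at $t=1$ it counts points of affine Springer fibres. The whole function has been expected to count points of the Hilbert schemes of the singularity: see \cite{ORS,GN} for torus knots, \cite{Ch} for a formulation with double affine Hecke algebras, and \cite{KTs} for the elliptic Hall algebra.

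Our main result (Theorem~\ref{thm:main}) proves this conjecture in its elliptic Hall algebra form. For a branch with local ring $\cO$, delta invariant $\delta$ and Newton pairs $(a_1,b_1),\dots,(a_g,b_g)$, over a field with $Q$ elements, it reads
\begin{equation}\label{eq:intro}
\sum_{I\subseteq\cO}t^{\dim\cO/I}\,P_{I/xI}[X]=\frac{q^{-\delta}}{1-t}\;\omega\,\varphi_{a_1,b_1}\cdots\varphi_{a_g,b_g}(e_1),\qquad Q=\frac1{qt}.
\end{equation}
Here $I$ runs over the ideals of finite codimension, $P_{I/xI}$ enumerates the flags of ideals between $I$ and $xI$, and $\varphi_{a,b}$ is the map of the rational shuffle theorem. The theorem holds in every characteristic and for any number of branches, which may be non-reduced or coloured by partitions.

At the level of Euler characteristics, that is, when $qt=1$, the statement is Maulik's theorem \cite{Mau}, conjectured in \cite{OS} and with colours in \cite{DHS}. With two parameters, the results known to us concern special families. Kivinen and Trinh \cite{KTr} treat $y^3=x^d$ with $3\nmid d$, and prove a variant with Quot schemes for all torus knots. Luan \cite{Lu} computes the series of certain non-reduced nodes. As a consequence of our theorem, the Hodge--Deligne polynomials of the punctual Hilbert schemes of any complex plane curve are explicit topological invariants. We also obtain the conjecture of Oblomkov, Rasmussen and Shende \cite{ORS} for all torus knots and for a family of their cables. We do not obtain it for all algebraic links, whose homology we do not compute.

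The proof follows Maulik's plan of comparing a coloured curve with its blow-up, but it counts sheaves on a surface over a finite field. Its starting point is a recursion (Lemma~\ref{lem:unfold}), coming from Serre duality, which turns a count of sheaves with a section into a count of chains of ideals. Such chains occur as torus fixed points in Donaldson--Thomas theory \cite{GSY}. We also use Hall algebra arguments in the style of \cite{Br}, the truncation of \cite{MS}, and the Grassmannians of \cite{NY}. The idea of recognising Macdonald polynomials by a count on the projective line is due to Mellit \cite{Me1}.

Section~2 collects what we need about symmetric functions. Section~3 defines coloured germs and their chains of ideals, and states the main theorem. Section~4 relates chains to sheaves and treats a smooth branch. Section~5 proves an identity for blow-ups, from which the main theorem follows. Section~6 lists what remains open, and Section~7 contains the applications to Hilbert schemes, link homology and tiered trees.

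\section{Symmetric functions}

Our notation is that of \cite{DILRV,Hag}. Thus $\Lambda$ is the algebra of symmetric functions over $\mathbb Q(q,t)$, with Hall scalar product $\langle\,,\rangle$ and involution $\omega$. Square brackets denote plethysm, and $\Exp[A]=\sum_nh_n[A]$. Put $M=(1-q)(1-t)$ and $f^*=f[X/M]$. For a partition $\nu$, writing $a,l,a',l'$ for the arm, leg, co-arm and co-leg of a cell, put $n(\nu)=\sum_i(i-1)\nu_i$ and
\[
B_\nu=\sum_{c\in\nu}q^{a'}t^{l'},\qquad T_\nu=q^{n(\nu')}t^{n(\nu)},\qquad w_\nu=\prod_{c\in\nu}(q^a-t^{l+1})(t^l-q^{a+1}).
\]
Let $\Ht_\nu$ be the modified Macdonald polynomials, with $\Ht_\nu[1]=1$, and define
\[
\nabla\Ht_\nu=T_\nu\Ht_\nu,\qquad D_kf=[z^k]\,f[X+M/z]\Exp[-zX].
\]
We use the following standard identities \cite{GHT,Hag}:
\begin{gather}
D_0\Ht_\nu=(1-MB_\nu)\Ht_\nu,\qquad \Exp\Big[-\frac{XY}M\Big]=\sum_\nu(-1)^{|\nu|}\frac{\Ht_\nu[X]\Ht_\nu[Y]}{w_\nu},\label{eq:cauchy}\\
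\Ht_\nu[X;1/q,1/t]=\frac{\omega\Ht_\nu}{T_\nu}=t^{-n(\nu)}\sum_\rho K_{\rho\nu}(1/q,t)\,s_\rho.\label{eq:invert}
\end{gather}
The Kostka coefficients $K_{\rho\nu}$ are polynomials, and $K_{\rho\nu}(0,0)=\delta_{\rho\nu}$.

\begin{definition}
For $f\in\Lambda$, let
\[
\ev_\nu(f)=(\omega f)[1-MB_\nu],\qquad \cS f=\Big(\sum_{i\ge0}e_i^*\Big)\sum_{j\ge0}(-1)^jh_j^\perp f.
\]
\end{definition}

Each $\ev_\nu$ is a ring homomorphism. The map $\cS$ takes values in the completion of $\Lambda$. It is injective, and
\begin{equation}\label{eq:omegaS}
\omega\cS f=\Exp[X/M]\cdot(\omega f)[X-1].
\end{equation}
The next statement is the identity of Garsia, Haiman and Tesler, written as an expansion in the Macdonald basis.

\begin{proposition}[{\cite[Theorem~I.1]{GHT}}]\label{prop:tesler}
If $g$ is homogeneous of degree $d$, then
\[
\cS\nabla g=(-1)^d\sum_\nu\ev_\nu(g)\frac{\Ht_\nu}{w_\nu}.
\]
\end{proposition}

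For coprime $a,b\ge0$, the elliptic Hall algebra \cite{BS,SV} provides an algebra homomorphism $f\mapsto f^{(a,b)}$ from $\Lambda$ to the operators on $\Lambda$. In \cite{BHMPS1,BHMPS2} the operator $f^{(a,b)}$ is written $f[-MX^{a,b}]$. We need only the following properties, which express the $GL_2(\mathbb Z)$ symmetry of that algebra.

\begin{proposition}[\cite{BS,BGLX,BHMPS1,BHMPS2}]\label{prop:eha}
Let $f$ be homogeneous of degree $d$. Then $f^{(a,b)}$ raises degrees by $bd$, and the following hold.
\begin{enumerate}
\item $f^{(0,1)}$ is multiplication by $f$, and $e_1^{(1,k)}=(-1)^kD_k$ for $k\ge0$.
\item $f^{(a+b,b)}=\nabla f^{(a,b)}\nabla^{-1}$.
\item For $a,b>0$, one can write $f^{(a,b)}$ as a non-commutative polynomial in $e_1^{(0,1)}$ and $e_1^{(1,0)}$ so that reversing the words and exchanging the two letters gives $f^{(b,a)}$.
\item For $a,b>0$, one can write $f^{(a,b)}$ as a homogeneous non-commutative polynomial of degree $ad$ in the $e_1^{(1,k)}$, $k\ge0$, so that replacing each $k$ by $k+1$ gives $f^{(a,a+b)}$.
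\end{enumerate}
\end{proposition}

We set $\varphi_{a,b}(f)=f^{(a,b)}\cdot1$. The following relation is essentially in \cite{GM}.

\begin{lemma}\label{lem:shear}
If $a,b>0$ and $f$ is homogeneous of degree $d$, then $\cS f^{(a,a+b)}=(-1)^{ad}f^{(a,b)}\cS$.
\end{lemma}

\begin{proof}
The ring homomorphism $\sum_j(-1)^jh_j^\perp$ multiplies $\Exp[-zX]$ by $1+z$. The substitution $X\mapsto X+M/z$ multiplies $\sum_ie_i^*$ by $1+1/z$. Hence $\cS D_{k+1}=D_k\cS$, and we conclude by Proposition~\ref{prop:eha}~(1) and~(4).
\end{proof}

From now on $k$ is a field with $Q$ elements, and we specialise
\[
q=\frac1{Qt},
\]
so that coefficients lie in $\mathbb Q((t))$. All the denominators above are products of binomials $1-q^it^j$ with $(i,j)\ne(0,0)$, and these remain non-zero.

\section{Combinatorial definitions}

\begin{definition}
Let $W$ be a module of finite length over $k[[y]]$. We let $P_W[X]$ be the symmetric function in which the coefficient of $\x_1^{\mu_1}\cdots\x_N^{\mu_N}$ is the number of flags of submodules $W=W_0\supseteq\dots\supseteq W_N=0$ with $\dim W_{a-1}/W_a=\mu_a$.
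\end{definition}

This is a modified Hall--Littlewood polynomial \cite[Chapters~II--III]{Mac}. By definition we have $P_W[X+Y]=\sum_{U\subseteq W}P_{W/U}[X]P_U[Y]$. Taking $X=1$ and $Y=-1$ shows that $P_U[-1]$ is the M\"obius function of the lattice of submodules of $U$. Therefore
\begin{equation}\label{eq:socle}
P_W[X-u]=\sum_{j\ge0}(-u)^jQ^{\binom j2}\sum_{\substack{U\subseteq\soc W\\ \dim U=j}}P_{W/U}[X].
\end{equation}

Let $R=k[[x,y]]$. A \emph{branch} $\gamma$ is given by an element $f_\gamma\in R$, up to units, which is irreducible over $\bar k$. We write $m_\gamma$ for its multiplicity, $\delta_\gamma$ for its delta invariant, and $\gamma\cdot\gamma'$ for intersection numbers. The coordinate axes are $L_x=\{x=0\}$ and $L_y=\{y=0\}$.

\begin{definition}
A \emph{coloured germ} is a finite formal sum $\bC=\sum_\gamma\lambda^\gamma\gamma$ of distinct branches, each carrying a partition $\lambda^\gamma$. The empty colour means that the branch is absent. The $i$-th \emph{layer} $C_i$ of $\bC$ is the divisor of $f_i=\prod_\gamma f_\gamma^{\lambda^\gamma_i}$. With $\lambda\cdot\mu=\sum_i\lambda_i\mu_i$, we put
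\[
\delta(\bC)=\sum_\gamma\delta_\gamma\,\lambda^\gamma\cdot\lambda^\gamma+\sum_{\{\gamma,\gamma'\}}(\gamma\cdot\gamma')\,\lambda^\gamma\cdot\lambda^{\gamma'},
\]
where the second sum is over unordered pairs of distinct branches.
\end{definition}

An ordinary curve germ is a coloured germ with one layer. It is reduced when all its colours are $(1)$, and then $\delta(\bC)$ is its usual delta invariant.

\begin{definition}
A \emph{chain} for $\bC$ is a sequence of ideals $J_1\subseteq J_2\subseteq\cdots$ of $R$, eventually equal to $R$, such that $J_i$ is contained in $f_iR$ with finite codimension. We set
\[
V(\bC)=\sum_{\text{chains}}t^{\sum_i\dim f_iR/J_i},\qquad Z(\bC)=q^{\delta(\bC)}\frac{V(\bC)}{V(\varnothing)}.
\]
\end{definition}

We now refine this series by a smooth branch $L$ which does not occur in $\bC$. Choose coordinates with $L=L_x$. For $N$ prime to $Q$, let $R_N=k[[\xi,y]]$ with $\xi^N=x$, graded by the exponent of $\xi$ modulo $N$. Extend the variables $\x_1,\dots,\x_N$ to all integer indices by $\x_{j+N}=t\x_j$.

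\begin{definition}\label{def:VN}
Summing over the chains of homogeneous ideals of $R_N$, defined as above, we set
\[
V_N(\bC,L)=\prod_{i\ge1}(t^{1-i}\x_i)^{C_i\cdot L}\sum_{\text{chains}}\ \prod_{i\ge1}\prod_{d\in\mathbb Z/N}\Big(\frac{\x_{i-d}}{\x_{i-d-1}}\Big)^{\dim(f_iR_N/J_i)_d}.
\]
\end{definition}

A homogeneous ideal amounts to ideals $J^0\subseteq\dots\subseteq J^{N-1}$ of $R$ with $xJ^{N-1}\subseteq J^0$, so the series does not depend on the coordinates. For $N=1$ and $\x_1=1$ it equals $V(\bC)$. The following proposition is proved in Section~\ref{sec:models}.

\begin{proposition}\label{prop:F}
There is a symmetric function $\bF(\bC,L)$, homogeneous of degree $\sum_iC_i\cdot L$, such that for all $N$ prime to $Q$
\[
(\omega\bF(\bC,L))(\x_1,\dots,\x_N)=q^{\delta(\bC)}\frac{V_N(\bC,L)}{V_N(\varnothing,L)}.
\]
In particular $\ev_\varnothing\bF(\bC,L)=Z(\bC)$. If $\bC$ has one layer, with local ring $\cO=R/f_1R$, then
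\[
\omega\bF(\bC,L_x)=q^{\delta(\bC)}\sum_{I\subseteq\cO}t^{\dim\cO/I}P_{I/xI}[X],
\]
where $I$ runs over the ideals of finite codimension.
\end{proposition}

For a partition $\lambda$, put
\[
Z_\lambda=\prod_{c\in\lambda}\frac1{1-q^{-a}t^{l+1}},\qquad \ff_\lambda=Z_\lambda\frac{\Ht_\lambda}{T_\lambda}.
\]
Thus $\ff_\varnothing=1$ and $\ff_{(1)}=e_1/(1-t)$.

Suppose that neither axis occurs in $\bC$. For each branch write $(\gamma\cdot L_y,\gamma\cdot L_x)=d_\gamma(a_\gamma,b_\gamma)$ with $a_\gamma,b_\gamma$ coprime. We call $a_\gamma/b_\gamma$ the \emph{slope} of $\gamma$. By repeatedly blowing up the nodes of the total transform of $xy=0$, one obtains a curve $E_{a,b}$ along which $y$ and $x$ vanish to orders $a$ and $b$. The strict transform of a branch of slope $a/b$ meets $E_{a,b}$ with multiplicity $d_\gamma$, at a rational point which is not such a node. We write $\bC_p$ for the germ at $p$ of the strict transform of $\bC$.

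\begin{definition}
With this notation, set
\[
g_{a,b}=\prod_p\bF(\bC_p,E_{a,b}),\qquad \Omega_\bC=\prod_{a/b}g_{a,b}^{(a,b)},\qquad \tau_\bC=\prod_\gamma T_{\lambda^\gamma}^{-d_\gamma(a_\gamma+b_\gamma-1)}.
\]
The first product is over the points where the branches of slope $a/b$ meet $E_{a,b}$. In the second, the slopes increase from left to right. Note that $\tau_\bC=1$ for a reduced curve.
\end{definition}

We can now state the main result, which is proved in Section~\ref{sec:blowup}.

\begin{theorem}\label{thm:main}
Let $\bC$ be a coloured germ in which neither axis occurs. For all partitions $\lambda$ and $\mu$,
\begin{align}
\bF(\bC+\lambda L_y,L_x)&=\tau_\bC\,\Omega_\bC\,\ff_\lambda,\label{eq:main1}\\
Z(\bC+\lambda L_y+\mu L_x)&=\tau_\bC\,Z_\mu\,\ev_\mu(\Omega_\bC\,\ff_\lambda).\label{eq:main2}
\end{align}
\end{theorem}

\begin{remark}\label{rem:terminates}
The theorem computes every $\bF(\bC,L)$ in finitely many steps. Let $r$ be the number of infinitely near points, the origin included, at which the reduced total transform of $\bC\cup L$ does not have normal crossings. If $r=0$, then in suitable coordinates $(\bC,L)=(\lambda L_y,L_x)$, and $\bF(\bC,L)=\ff_\lambda$. If $r>0$, then in any coordinates with $L=L_x$ each pair $(\bC_p,E_{a,b})$ has a smaller value of $r$. For one reduced branch the successive slopes are the Newton pairs, and we obtain \eqref{eq:intro}.
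\end{remark}

\begin{example}
For the cusp $y^2=x^3$ we get $(1-t)\bF=\nabla e_2=s_2+(q+t)s_{11}$. Its ideals are therefore counted by $(1+Qt^2)/(1-t)$. For $y(y^2-x^3)=0$ we have $\delta=4$ and
\[
(1-t)^2\bF=e_1^{(3,2)}e_1=\nabla(e_1e_2-Me_3).
\]
Applying $q^{-4}\ev_\varnothing$ to $\bF$ gives $1+t+(1+Q)t^2+(1+Q+Q^2)t^3+(1+Q+2Q^2)t^4+\cdots$. Indeed, in codimension four there are $1+Q+Q^2$ ideals inside $(x,y)^2$ and $Q^2$ ideals $(y-cx^2-c'x^3,x^4)$.
\end{example}

\section{Chains of ideals and sheaves}

In this section we show that the series of Section~3 are the local factors of a count of sheaves on a surface.

\subsection{Sheaves with a section}

\begin{definition}
A \emph{marked curve} is a reduced curve $\Gamma$ on a smooth projective surface $S$ over $k$, with finitely many closed points $p\in\Gamma$, the \emph{marks}. Each mark carries a positive integer $N_p$ prime to $Q$ and a smooth curve $L_p\subset S$ which meets $\Gamma$ exactly in $p$. The curves $L_p$ are pairwise disjoint.
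\end{definition}

Let $\rho\colon\mathbb S\to S$ be the root stack with divisors $\LL_p$ such that $N_p\LL_p=\rho^*L_p$. It is smooth and tame, and $\rho_*$ is exact. Serre duality holds on $\mathbb S$ \cite{Ni}, with canonical sheaf
\[
\cK=\rho^*\cO_S\big(K_S+\textstyle\sum_pL_p\big)\otimes\cO\big(-\sum_p\LL_p\big).
\]
We count coherent sheaves $\cF$ on $\mathbb S$ which are supported set-theoretically over $\Gamma$. We call $F=\rho_*\cF$ the \emph{underlying sheaf}. Let $\beta$ be its one-dimensional cycle, and let $|\beta|$ be the sum of the multiplicities of $\beta$. Put $\chi_\beta=-\beta\cdot(\beta+K_S)/2$ and $F_{p,a}=\rho_*(\cF(-a\LL_p))$. With one variable $z$ for each component of $\Gamma$, define
\[
\wt(\cF)=z^\beta\,Q^{\chi_\beta}\,t^{\chi(F)}\prod_p\prod_{a=1}^{N_p}\x_{p,a}^{(\chi(F_{p,a-1})-\chi(F_{p,a}))/\deg p}.
\]
A sheaf is \emph{pure} if it has no non-zero subsheaf of finite length. A pure $\cF$ is the same as a pure $F$ with a flag of submodules in each $F|_{L_p}$ \cite{BV}. Summing over these flags produces the factor $\prod_pP_{F|_{L_p}}(\x_{p,1},\dots,\x_{p,N_p})$. The simple sheaf at a mark with the character of $\cO(r\LL_p)$ has weight $\x_{p,r+1}/\x_{p,r}$, where $\x_{p,j+N_p}=t^{\deg p}\x_{p,j}$.

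The Euler form on our sheaves is $\chi(\cF'',\cF')=-\beta'\cdot\beta''$. For sheaves pulled back from $S$ this is Riemann--Roch, so it is enough to see that simple sheaves pair to zero with every $\cF$. Such a pairing is a combination of the generic ranks of $\cF$ and of the isotypic parts of its derived restrictions to the $\LL_p$, and these ranks vanish. Since $\chi_{\beta'+\beta''}=\chi_{\beta'}+\chi_{\beta''}-\beta'\cdot\beta''$, Serre duality for $\Ext^2$ gives
\begin{equation}\label{eq:ext}
\frac{|\Ext^1(\cF'',\cF')|}{|\Hom(\cF'',\cF')|}\,\wt(\cF'\oplus\cF'')=|\Hom(\cF'\otimes\cK^{-1},\cF'')|\,\wt(\cF')\,\wt(\cF'').
\end{equation}

Fix $n$, and work modulo the monomials $z^\beta$ with $|\beta|>n$. We also write $\cO_C$ for $\rho^*\cO_C$.

\begin{definition}
A class $\cT$ of sheaves is \emph{admissible} if:
\begin{enumerate}
\item it is closed under quotients and extensions, and contains the sheaves of finite length;
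\item it contains $\cK^{-r}\otimes\cO_C$ for $0\le r<n$ and all effective divisors $C$ supported on $\Gamma$ with $|C|\le n$;
\item for given $\beta$, it has only finitely many pure members with $\chi(F)$ below any given bound.
\end{enumerate}
\end{definition}

Let $\cT_c$ be the class of sheaves such that every quotient $F''$ of $F$ has $\chi(F'')\ge-c|\beta(F'')|$. It is admissible for large $c$, independently of the $N_p$. Condition (3) holds because pure sheaves with given Hilbert polynomial and slopes bounded below form a bounded family.

For a class $\mathcal U\subseteq\cT$ containing $0$ and any coherent sheaf $\mathcal A$ on $\mathbb S$, put
\[
\Phi_{\mathcal U}(\mathcal A)=\sum_{\cF\in\mathcal U}\frac{|\Hom(\mathcal A,\cF)|}{|\Aut\cF|}\,\wt(\cF),\qquad \cR_{\mathcal U}=\frac{\Phi_{\mathcal U}(\cO_{\mathbb S})}{\Phi_{\mathcal U}(0)}.
\]
By (3), the coefficient of each $z^\beta$ is a monomial times a power series in $t$ and the weights of the simple sheaves.

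A colouring $\bl$ of the components of $\Gamma$ by partitions has layers $C_1\ge C_2\ge\cdots$, as in the local case. We attach to it the monomial
\[
\mathsf m(\bl)=\prod_{i\ge1}z^{C_i}\,q^{-\chi_{C_i}}\,t^{(1-i)K_S\cdot C_i}.
\]
For a closed point $p\in\Gamma$, let $V_p(\bl)$ be the series $V$ of the germ at $p$, or the series $V_{N_p}(\,\cdot\,,L_p)$ if $p$ is a mark. It is formed over the residue field of $p$, with $t^{\deg p}$ in place of $t$.

\begin{lemma}\label{lem:unfold}
If $\cT$ is admissible, then $\cR_\cT=\sum_{\bl}\mathsf m(\bl)\prod_{p\in\Gamma}V_p(\bl)$.
\end{lemma}

\begin{proof}
Sort the maps $\mathcal A\to\cF$ by their image $\mathcal I$, viewed as a quotient of $\mathcal A$. If $\mathcal I\in\cT$, then $\cF$ lies in $\cT$ if and only if $\cF''=\cF/\mathcal I$ does. The embeddings $\mathcal I\to\cF$ with given cokernel $\cF''$, each counted with weight $1/|\Aut\cF|$, add up to
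\[
\frac{|\Ext^1(\cF'',\mathcal I)|}{|\Hom(\cF'',\mathcal I)|\,|\Aut\cF''|}.
\]
So, provided that the quotients which occur lie in $\cT$, equation \eqref{eq:ext} gives
\begin{equation}\label{eq:recursion}
\Phi_\cT(\mathcal A)=\sum_{\mathcal A\twoheadrightarrow\mathcal I}\wt(\mathcal I)\,\Phi_\cT(\mathcal I\otimes\cK^{-1}).
\end{equation}

Start from $\mathcal A=\cO_{\mathbb S}$ and iterate on the terms with $\mathcal I\ne0$. The $i$-th quotient is $\cK^{1-i}\otimes\cO/\mathcal J_i$, for ideal sheaves $\mathcal J_1\subseteq\mathcal J_2\subseteq\cdots$. It is an extension of $\cK^{1-i}\otimes\cO_{C_i}$ by a sheaf of finite length, where $C_1\ge C_2\ge\cdots$. Only the terms with $\sum_i|C_i|\le n$ matter. For these, $C_i=0$ when $i>n$, so all the quotients lie in $\cT$. The remainder after $r$ steps contains the weights of at least $r-n$ non-zero sheaves of finite length, so it tends to zero. Hence
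\[
\cR_\cT=\sum_{\mathcal J_1\subseteq\mathcal J_2\subseteq\cdots}\ \prod_{i\ge1}\wt(\cK^{1-i}\otimes\cO/\mathcal J_i),
\]
where $\mathcal J_i=\cO$ for large $i$. Once the layers are fixed, the ideals are chosen independently at each closed point. The sheaves $\cK^{1-i}\otimes\cO_{C_i}$ contribute $\mathsf m(\bl)$ and the prefactors of Definition~\ref{def:VN}. The sheaves of finite length contribute the sums over chains.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $\cT$ be admissible. Let $\cV\subseteq\cT$ be closed under quotients, extensions and tensoring by $\cK^{-1}$, and suppose that $H^1$ vanishes on $\cV$. Let $\mathcal U$ consist of the members of $\cT$ with no non-zero subsheaf in $\cV$. Then $\cR_\cT=\cR_\cV\,\cR_{\mathcal U}$.
\end{lemma}

\begin{proof}
Every $\cF\in\cT$ has a unique subsheaf $\cF'\in\cV$ with quotient $\cF''\in\mathcal U$, and every such extension lies in $\cT$. We have $\Hom(\cF'\otimes\cK^{-1},\cF'')=0$ and $h^0(\cF)=h^0(\cF')+h^0(\cF'')$. By \eqref{eq:ext}, both $\Phi_\cT(\cO)$ and $\Phi_\cT(0)$ factor.
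\end{proof}

Taking for $\cV$ the sheaves of finite length, we find that the pure members of $\cT$ satisfy
\begin{equation}\label{eq:pure}
\cR_{\mathrm{pure}}=\sum_{\bl}\mathsf m(\bl)\prod_{p\in\Gamma}\frac{V_p(\bl)}{V_p(\varnothing)}.
\end{equation}

\subsection{A smooth branch}

\begin{proposition}\label{prop:smooth}
For every partition $\lambda$ and every $N$ prime to $Q$,
\[
Z(\lambda L_y)=Z_\lambda,\qquad \frac{V_N(\lambda L_y,L_x)}{V_N(\varnothing,L_x)}=(\omega\ff_\lambda)(\x_1,\dots,\x_N).
\]
Moreover, if $Z_{\lambda,p}$ denotes $Z(\lambda L_y)$ formed over the residue field of $p$ with the variable $t^{\deg p}$, then
\begin{equation}\label{eq:A}
A_\lambda\coloneqq t^{|\lambda|+2n(\lambda)}\prod_{p\in\mathbb P^1}Z_{\lambda,p}=(-qt)^{|\lambda|}\frac{T_\lambda^2}{w_\lambda}.
\end{equation}
\end{proposition}

\begin{proof}
Take $\Gamma=\mathbb P^1\times\{0\}\subset\mathbb P^1\times\mathbb P^1$, marked by fibres over rational points, and set $z=1/Q$. Let $G_\lambda=V_N(\lambda L_y,L_x)/(V_N(\varnothing,L_x)Z(\lambda L_y))$. The right side of \eqref{eq:pure} is then $\sum_\lambda A_\lambda\prod_pG_\lambda[X_p]$. We compute the left side for two and for three marks.

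A pure sheaf is a vector bundle on $\mathbb P^1$ with flags, together with a nilpotent endomorphism which preserves the flags. There are $Q^{m^2-m}$ nilpotent matrices of size $m$. By the Krull--Schmidt theorem, $\Phi(0)$ is a product over the indecomposable bundles with flags. One of weight $v$, whose endomorphism ring has residue field $k$, contributes
\[
\phi(v)=\sum_{m\ge0}\frac{Q^{m^2-m}}{|GL_m(k)|}v^m=1+\frac v{Q-1}+\cdots,\qquad\text{where}\quad\phi(Qv)=\frac{\phi(v)}{1-v}.
\]
Its contribution to $\Phi(\cO)$ is $\phi(Q^{h^0}v)$.

\emph{Two marks.} By the Birkhoff decomposition (see \cite{Me1}), the indecomposables are the line bundles
\[
\mathcal L(i,j,e)=\cO(e-1)\otimes\cO((i-1)\LL_1+(j-1)\LL_2),\qquad 1\le i\le N_1,\quad 1\le j\le N_2.
\]
They have weight $t^e\x_i\mathsf y_j$ and $h^0=\max(e,0)$. Let a bar denote the substitution $(q,t)\mapsto(1/q,1/t)=(Qt,1/t)$, and put $\kappa=\sum_{0\le r<e}Q^rt^e=-1/\overline M$. We obtain
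\begin{equation}\label{eq:two}
\sum_\lambda A_\lambda G_\lambda[X]G_\lambda[Y]=\prod_{i,j}\prod_{0\le r<e}\frac1{1-Q^rt^e\x_i\mathsf y_j}=\Exp[\kappa XY].
\end{equation}
Suppose that $N_1=N_2\ge n$. In degree $n$, the right side is a non-degenerate tensor on the space of symmetric polynomials of degree $n$. The left side writes it as a sum of as many pure tensors as its rank. So the $G_\lambda$ with $\lambda\vdash n$ form a basis of that space. Now let $N_1$ be arbitrary and compare the coefficients of $G_\lambda[Y]$. We see that $G_\lambda$ is the specialisation of one symmetric function for all $N$. The case $N=1$ gives $G_\lambda[1]=1$.

\emph{Three marks.} Evaluate the third alphabet at $1+\eta$, with $\eta^2=0$. The new indecomposables are sums $\bigoplus_\alpha\mathcal L_\alpha$ of the line bundles above, with a line $\langle\sum_\alpha v_\alpha\rangle$ in the third fibre. Clearly all $v_\alpha$ must be non-zero. If $\Hom(\mathcal L_\alpha,\mathcal L_{\alpha'})\ne0$ for some $\alpha\ne\alpha'$, then some such map does not vanish at the third mark, and an automorphism makes $v_{\alpha'}=0$. So there are no non-zero maps between different summands. Conversely, each set of line bundles with this property gives exactly one indecomposable, whose endomorphisms are the scalars.

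There is a non-zero map $\mathcal L(i,j,e)\to\mathcal L(i',j',e')$ exactly when $e'-e\ge\mathbf 1_{i'<i}+\mathbf 1_{j'<j}$. So the condition is that the $i$ are distinct, the $j$ are distinct, and $e-e'=\mathbf 1_{j<j'}$ whenever $i<i'$. List the $n$ summands by increasing $i$. Then $e$ equals $e_0+1$ on the first $r$ of them and $e_0$ on the others, for some $e_0$ and some $0\le r<n$, and this determines the relative order of the $j$. Thus, given the set of the $i$ and the set of the $j$, there is one indecomposable for each value of $\chi=ne_0+r$. It has $h^0=\max(\chi,0)$. Taking the coefficient of $\eta$, we find scalars $b_\lambda$ such that
\[
\sum_\lambda A_\lambda b_\lambda G_\lambda[X]G_\lambda[Y]=\kappa\Exp[\kappa XY]\sum_{n\ge1}e_n[X]e_n[Y]=\kappa(\overline{D_0}-1)\Exp[\kappa XY].
\]
The last equality is immediate from the definition of $D_0$, acting on $X$.

\emph{Conclusion.} Comparing with \eqref{eq:two}, each $G_\lambda$ is an eigenvector of $\overline{D_0}$. The eigenvalues of this operator are distinct, since $\overline{B_\nu}=\sum_cQ^{a'}t^{a'-l'}$ determines the lengths of the diagonals of $\nu$. Hence $G_\lambda=\omega\Ht_\nu/T_\nu$ for some $\nu$. By \eqref{eq:invert}, the term of lowest order in $t$ of this function is $t^{-n(\nu)}s_\nu$. By Definition~\ref{def:VN}, that of $G_\lambda$ is $t^{-n(\lambda)}\x^\lambda$ times a series in the $\x_{a+1}/\x_a$, $1\le a<N$, with constant term $1$. So $\nu=\lambda$.

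Now \eqref{eq:cauchy} and \eqref{eq:two} give $A_\lambda=(-1)^{|\lambda|}/\overline{w_\lambda}$, which is \eqref{eq:A}. With $h=a+l+1$, this says that
\[
\prod_{p\in\mathbb P^1}Z_{\lambda,p}=\prod_{c\in\lambda}\frac1{(1-Q^at^h)(1-Q^{a+1}t^h)}.
\]
The series $Z_\lambda=\prod_c(1-Q^at^h)^{-1}$ has the same Euler product. Suppose that $Z(\lambda L_y)\ne Z_\lambda$ over some finite field. Choose the field so that the first difference occurs in the least possible degree in $t$. In that degree the Euler products differ by $Q+1$ times this difference, a contradiction.
\end{proof}

\subsection{Global models}\label{sec:models}

A \emph{model} of $(\bC,L)$ is a marked curve with a rational mark $o$ and the following properties.
\begin{itemize}
\item The germ of $(\Gamma,L_o)$ at $o$ is isomorphic to the pair formed by the support of $\bC$ and by $L$.
\item Each component of $\Gamma$ has exactly one branch at $o$, and $\Gamma$ is smooth away from $o$.
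\item Each component carries one further mark $p$, at which $L_p$ is transversal to it.
\end{itemize}
Models exist. Reduced plane curve germs are finitely determined, so we may assume that $L$ and the branches of $\bC$ have polynomial equations. They then define distinct irreducible curves in $\mathbb P^2$. On each component of $\Gamma$, choose a closed point which is smooth on the union of these curves. Through each such point, choose an irreducible curve which is transversal there and avoids the other marks. Finally, blow up points other than the marks until all these curves are smooth and disjoint away from the marks, and take strict transforms.

By Proposition~\ref{prop:smooth}, the further marks contribute to \eqref{eq:pure} a product of Macdonald polynomials in separate alphabets, indexed by $\bl$. These products are linearly independent, so we can extract the term of a single colouring.

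\begin{proof}[Proof of Proposition~\ref{prop:F}]
Take a model. The left side of \eqref{eq:pure} involves the variables of $o$ only through the symmetric functions $P_{F|_{L_o}}$, which do not depend on $N_o$. Extracting the term of the colouring $\bC$ gives the first assertion.

Now let $\bC$ have a single layer $C$, which we view as a divisor on $S$. Let $\cV$ be the class of sheaves supported at $o$. Consider the pairs $(\cF,\sigma)$ in which the section $\sigma$ induces an isomorphism $\cO_C\to\cF$ away from $o$. Let $\Sigma$ be the sum of $\wt(\cF)/|\Aut(\cF,\sigma)|$ over these pairs. Let $v$ be the monomial $\wt(\cO_C)$ with the variables of $o$ omitted. Sorting by the image of $\sigma$ and iterating \eqref{eq:recursion} in $\cV$ gives
\[
\Sigma=v\,V_N(\bC,L)\,\Phi_\cV(0),\qquad\text{and likewise}\qquad\Phi_\cV(\cO)=V_N(\varnothing,L)\,\Phi_\cV(0).
\]
We may instead sort by the largest subsheaf $\cF'$ of finite length. A section of $\cF/\cF'$ has $|H^0(\cF')|$ lifts. So by \eqref{eq:ext}, $\Sigma$ is $\Phi_\cV(\cO)$ times the sum over the pure pairs.

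Pure pairs have no non-trivial automorphisms. Their underlying sheaves are the duals $I^\vee\supseteq\cO_C$ of the ideals $I\subseteq\cO_C$ cosupported at $o$, and $\chi(I^\vee)=\chi_C+\dim\cO_C/I$ \cite[Appendix~B]{PT}. Near $o$, the module $I^\vee$ is also the dual of $I$ over $k[[x]]$. So $I^\vee/xI^\vee$ and $I/xI$ are isomorphic $k[[y]]$-modules. The sum over the pure pairs is therefore $v\sum_It^{\dim\cO/I}P_{I/xI}$, and the second assertion follows.
\end{proof}

\section{An identity for blow-ups}\label{sec:blowup}

Blow up the origin. Let $E$ be the exceptional curve, let $\widetilde L$ be the strict transform of $L$, and let $p_0=E\cap\widetilde L$. For $p\in E$, let $\bC_p$ be the germ at $p$ of the strict transform of $\bC$. Put
\[
m=\sum_\gamma m_\gamma|\lambda^\gamma|,\qquad T_\bC=\prod_\gamma T_{\lambda^\gamma}^{m_\gamma}.
\]
We shall deduce Theorem~\ref{thm:main} from the following identity, in which the product is over the points with $\bC_p\ne\varnothing$.

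\begin{theorem}\label{thm:blowup}
For every coloured germ $\bC$ and every smooth branch $L$ not occurring in it,
\[
T_\bC\;\cS\,\bF(\bC,L)=(-1)^m\sum_\nu\frac{T_\nu}{w_\nu}\,\frac{\bF(\bC_{p_0}+\nu E,\widetilde L)}{Z_\nu}\prod_{p\ne p_0}\frac{Z(\bC_p+\nu E)}{Z_\nu}.
\]
\end{theorem}

\subsection{Sheaves on the blow-up}

Take a model of $(\bC,L)$, and let $\pi\colon\widetilde S\to S$ be the blow-up of $o$. The curve $\pi^{-1}(\Gamma)$ is marked by the strict transforms of the $L_p$. Call a sheaf $F$ on $\widetilde S$ \emph{generated} if $\pi^*\pi_*F\to F$ is onto. Such a sheaf has $R^1\pi_*F=0$, so generated sheaves are closed under quotients and extensions.

\begin{lemma}\label{lem:grass}
Let $G$ be a pure sheaf on $S$ supported on $\Gamma$, and let $W=G|_{L_o}$. The generated sheaves $F$ with an isomorphism $\pi_*F\cong G$ correspond bijectively to the subspaces $U\subseteq\soc W$. If $\dim U=j$, then $F$ is pure and
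\[
\beta(F)=\pi^*\beta(G)-jE,\qquad R\pi_*F=G,\qquad F|_{\widetilde L_o}\cong W/U.
\]
\end{lemma}

\begin{proof}
Near $o$, take a minimal presentation $0\to\cO^r\xrightarrow{A}\cO^r\to G\to0$, so that $A(o)=0$. It remains exact on $\widetilde S$, whence $R\pi_*\pi^*G=G$. Thus the sheaves in question are the quotients of $\pi^*G$ by subsheaves with $R\pi_*=0$. Such a subsheaf is a direct sum of copies of $\cO_E(-1)$ \cite{Or}.

Since $A$ vanishes on $E$, the subsheaf of $\pi^*G$ annihilated by the ideal of $E$ is
\[
A\,\cO(E)^r/A\,\cO^r\cong k^r\otimes\cO_E(-1).
\]
So the possible kernels are the sheaves $U\otimes\cO_E(-1)$ with $U\subseteq k^r$. The preimage of such a kernel in $\cO(E)^r$ is locally free. Hence $F$ has projective dimension one, and it is pure. Restriction to $\widetilde L_o\cong L_o$ therefore gives an exact sequence $0\to U\to W\to F|_{\widetilde L_o}\to0$. The $k[[y]]$-module $W$ needs $r$ generators, so its socle has dimension $r$ and is the image of $k^r$.
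\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
On the root stack of $\widetilde S$, let $\widetilde\cT$ be the class of sheaves whose underlying sheaf $F$ is generated and satisfies $\pi_*F\in\cT_c$. We check that it is admissible for large $c$.

It contains the sheaves of finite length, and it is closed under extensions because $R^1\pi_*$ vanishes on it. It is closed under quotients because $\pi_*$ takes a surjection to a map with cokernel of finite length. For given $\beta$ and bounded $\chi$ there are finitely many choices of $\pi_*F$, and hence of the quotient $F$ of $\pi^*\pi_*F$. The class is stable under twisting by $\LL_p$, since $\cF\to\cF(\LL_p)$ has cokernel of finite length. Finally $K_{\widetilde S}+\widetilde L_o=\pi^*(K_S+L_o)$, so $\cK^{-1}$ is the twist by $\sum_p\LL_p$ of a line bundle pulled back from $S$. This gives condition (2).

The same description of $\cK^{-1}$ shows that the class $\cV$ of members of $\widetilde\cT$ with $\beta\in\mathbb NE$ satisfies the hypotheses of Lemma~\ref{lem:factor}. A pure member of $\widetilde\cT$ has a non-zero subsheaf in $\cV$ exactly when $\Hom(\cO_E,F)\ne0$, that is, when $\pi_*F$ is not pure. So the class $\mathcal U$ of that lemma consists of the sheaves of Lemma~\ref{lem:grass} with $G\in\cT_c$, equipped with arbitrary flags.

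Set $z_E=-1$. Nothing is lost, since the degree in the alphabet $X$ of the mark $p_0$ still records the multiplicity of $E$. We have $\chi_{\pi^*\beta-jE}=\chi_\beta+\binom j2$. By Lemma~\ref{lem:grass} and \eqref{eq:socle}, summing over the sheaves $F$ above a given $G$ replaces $P_W[X]$ by $(-1)^{\operatorname{mult}_o\beta(G)}P_W[X-1]$. It changes neither $h^0$ nor $\chi$. This replacement is a ring homomorphism, so
\begin{equation}\label{eq:compare}
\cR_{\widetilde\cT}/\cR_\cV=\cR_{\mathcal U}=\cR_{\mathrm{pure}}\big|_{X\mapsto X-1,\ z_\gamma\mapsto(-1)^{m_\gamma}z_\gamma},
\end{equation}
where $\cR_{\mathrm{pure}}$ refers to $S$.

Expand the left side by Lemma~\ref{lem:unfold}, noting that $\cR_\cV$ is the part of $\cR_{\widetilde\cT}$ with all $z_\gamma=0$. Expand the right side by \eqref{eq:pure}. Then extract the colouring $\bl$ of $\bC$, and cancel the factors of the points of $\Gamma\setminus\{o\}$. It remains to identify the monomials.

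Let $E$ have colour $\nu$, and put $m_i=\sum_\gamma m_\gamma\lambda^\gamma_i$. The $i$-th layer on $\widetilde S$ is $\pi^*C_i-(m_i-\nu_i)E$, so
\[
\frac{\mathsf m(\bl,\nu)}{\mathsf m(\bl)}=\Big(\prod_iq^{m_i\nu_i-\binom{m_i}2}t^{(1-i)m_i}\Big)\cdot(-1)^{|\nu|}q^{-|\nu|-n(\nu')}t^{n(\nu)}.
\]
The blow-up lowers $\delta_\gamma$ by $\binom{m_\gamma}2$ and $\gamma\cdot\gamma'$ by $m_\gamma m_{\gamma'}$. Hence the factor in parentheses equals
\[
T_\bC^{-1}\,q^{\sum_p\delta(\bC_p+\nu E)-\delta(\bC)}.
\]
By \eqref{eq:A}, the other factor times $\prod_{p\in E}Z_{\nu,p}$ equals $T_\nu/w_\nu$. In particular, by Proposition~\ref{prop:smooth} and \eqref{eq:cauchy},
\[
\frac{\cR_\cV}{\prod_pV_p(\varnothing)}=\sum_\nu\frac{\omega\Ht_\nu}{w_\nu}=\Exp[X/M].
\]
Since $n$ and the $N_p$ may be taken arbitrarily large, \eqref{eq:compare} becomes
\[
\sum_\nu\frac{T_\nu}{w_\nu}\frac{\omega\bF(\bC_{p_0}+\nu E,\widetilde L)}{Z_\nu}\prod_{p\ne p_0}\frac{Z(\bC_p+\nu E)}{Z_\nu}=(-1)^mT_\bC\Exp[X/M]\,(\omega\bF(\bC,L))[X-1].
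\]
Apply $\omega$ and use \eqref{eq:omegaS}.
\end{proof}

\subsection{Good pairs}

\begin{definition}
A pair $(\bC,L)$ is \emph{good} if $Z(\bC+\nu L)=Z_\nu\,\ev_\nu\bF(\bC,L)$ for every partition $\nu$.
\end{definition}

\begin{lemma}\label{lem:node}
The pair $(\lambda L_y,L_x)$ is good.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:smooth}, $\bF(\lambda L_y,L_x)=\ff_\lambda$. Theorem~\ref{thm:blowup} for this pair reads
\[
\cS\nabla\ff_\lambda=(-1)^{|\lambda|}\sum_\nu\frac{\Ht_\nu}{w_\nu}\,\frac{Z(\lambda\widetilde L_y+\nu E)}{Z_\nu}.
\]
The curves $\widetilde L_y$ and $E$ are transversal, so the claim follows from Proposition~\ref{prop:tesler}.
\end{proof}

\begin{lemma}\label{lem:scalar}
If all the pairs $(\bC_p,E)$ are good, then $T_\bC\,Z(\bC)=\ev_\varnothing\nabla\prod_p\bF(\bC_p,E)$.
\end{lemma}

\begin{proof}
The function $g=\prod_p\bF(\bC_p,E)$ has degree $m$. Choose any smooth branch $L$ not in $\bC$, and let $n$ be the degree of $\bF(\bC,L)$. Apply the homomorphism $f\mapsto(\omega f)[u]$ to Theorem~\ref{thm:blowup}. It sends $\Ht_\nu$ to $u^{|\nu|}T_\nu$, and it sends $\bF(\bC_{p_0}+\nu E,\widetilde L)$ to $u^{n-m+|\nu|}Z(\bC_{p_0}+\nu E)$. By the hypothesis, Proposition~\ref{prop:tesler} and \eqref{eq:omegaS}, we obtain
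\[
T_\bC\,(\omega\bF(\bC,L))[u-1]=u^{n-m}(\omega\nabla g)[u-1].
\]
Now take the coefficient of $u^n$.
\end{proof}

Define a symmetric bilinear form on $\Lambda$ by $(f,g)=\ev_\varnothing\nabla(\nabla^{-1}f\cdot\nabla^{-1}g)$.

\begin{lemma}\label{lem:adjoint}
We have $(f,\ff_\mu)=Z_\mu\,\ev_\mu(f)$. For $a,b>0$, the operators $g^{(a,b)}$ and $g^{(b,a)}$ are adjoint.
\end{lemma}

\begin{proof}
Lemmas~\ref{lem:node} and~\ref{lem:scalar} give $(\ff_\lambda,\ff_\mu)=Z(\lambda L_y+\mu L_x)=Z_\mu\ev_\mu(\ff_\lambda)$, and the first claim follows by linearity. It implies that $(e_1f,\ff_\mu)=(1-MB_\mu)(f,\ff_\mu)=(f,D_0\ff_\mu)$. So $e_1^{(0,1)}$ and $e_1^{(1,0)}$ are adjoint, and Proposition~\ref{prop:eha}~(3) gives the second claim.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proposition}\label{prop:step}
Theorem~\ref{thm:main} holds for $\bC$ if all the pairs $(\bC_p,E_{a,b})$ are good.
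\end{proposition}

\begin{proof}
We use induction on the largest value of $a_\gamma+b_\gamma$. The case $\bC=\varnothing$ is Proposition~\ref{prop:smooth} and Lemma~\ref{lem:node}. Otherwise split the operator according to the slopes, and define $h$, by
\[
\Omega_\bC=\Omega_<\,g_{1,1}^{(1,1)}\,\Omega_>,\qquad h=g_{1,1}^{(1,1)}\,\Omega_>\,\ff_\lambda.
\]
Blow up the origin, so that $E=E_{1,1}$. For each branch of $\bC$, the exponent $d_\gamma(a_\gamma+b_\gamma-1)$ drops by $m_\gamma=d_\gamma\min(a_\gamma,b_\gamma)$, and it disappears if the slope is $1$. So in the computations below, the monomials given by induction combine with $T_\bC^{-1}$ to give exactly $\tau_\bC$. We omit all of them from the notation.

At the point $\widetilde L_y\cap E$ use the coordinates $(x,y/x)$. A slope $a/b>1$ becomes $(a-b)/b$. By induction and Proposition~\ref{prop:eha}~(2), the germ there of the strict transform of $\bC+\lambda L_y$ forms a good pair with $E$, and its function $\bF$ is $\nabla^{-1}\Omega_>\nabla\ff_\lambda$. Together with the branches of slope $1$, this gives
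\begin{equation}\label{eq:rest}
\prod_{p\ne p_0}\bF((\bC+\lambda L_y)_p,E)=T_\lambda\nabla^{-1}h,
\end{equation}
and all these pairs are good.

At $p_0=\widetilde L_x\cap E$ first use the coordinates $(x/y,y)$. A slope $a/b<1$ becomes $a/(b-a)$. By induction,
\[
\bF(\bC_{p_0}+\nu E,\widetilde L_x)=\Omega'\ff_\nu,\qquad\text{where}\quad\Omega'=\prod_{a/b<1}g_{a,b}^{(a,b-a)}.
\]
Apply Theorem~\ref{thm:blowup} to $(\bC+\lambda L_y,L_x)$. The factor $T_\lambda$ cancels, and Proposition~\ref{prop:tesler} gives
\[
\cS\,\bF(\bC+\lambda L_y,L_x)=(-1)^m\,\Omega'\sum_\nu\ev_\nu(\nabla^{-1}h)\frac{\Ht_\nu}{w_\nu}=(-1)^{m-\deg h}\,\Omega'\,\cS h.
\]
Here $m-\deg h=\sum_{a/b<1}a\deg g_{a,b}$. By Lemma~\ref{lem:shear} the right side is $\cS\,\Omega_<h$. Since $\cS$ is injective, this proves \eqref{eq:main1}.

Next use the coordinates $(y,x/y)$ at $p_0$. A slope $a/b<1$ becomes $(b-a)/a$, and the order of the slopes is reversed. By induction, the germ at $p_0$ of the strict transform of $\bC+\mu L_x$ forms a good pair with $E$, and its function $\bF$ is $T_\mu\nabla^{-1}\Omega''\ff_\mu$. Here $\Omega''$ is the product of the operators $g_{a,b}^{(b,a)}$ with $a/b<1$, in reverse order. By Lemma~\ref{lem:adjoint}, it is the adjoint of $\Omega_<$. Lemma~\ref{lem:scalar} and \eqref{eq:rest} now give
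\[
Z(\bC+\lambda L_y+\mu L_x)=(h,\Omega''\ff_\mu)=(\Omega_<h,\ff_\mu)=Z_\mu\,\ev_\mu(\Omega_\bC\ff_\lambda),
\]
which is \eqref{eq:main2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Equations \eqref{eq:main1} and \eqref{eq:main2} together imply that $(\bC+\lambda L_y,L_x)$ is good. So every pair is good, by induction on the number $r$ of Remark~\ref{rem:terminates}: the case $r=0$ is Lemma~\ref{lem:node}, and the inductive step is Proposition~\ref{prop:step}. Hence the hypothesis of that proposition always holds.
\end{proof}

\section{Conjectures and open problems}

Theorem~\ref{thm:main} is an identity of point counts, and it does not imply positivity. The following statement is the Schur version of a conjecture of \cite{CD}; see also \cite{KTs}.

\begin{conjecture}
For all pairs $(a_i,b_i)$ of coprime positive integers, the Schur coefficients of $\varphi_{a_1,b_1}\cdots\varphi_{a_g,b_g}(e_1)$ lie in $\mathbb N[q,t]$.
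\end{conjecture}

By Corollary~\ref{cor:hilb} below, the conjecture of \cite{ORS} for general links no longer involves Hilbert schemes. What is left is a question about link homology alone.

\begin{problem}
Show that the Poincar\'e series of the triply graded homology of every algebraic link is given by the right side of \eqref{eq:ors}.
\end{problem}

\section{Hilbert schemes, link homology and tiered trees}

\subsection{Hilbert schemes}

Let $C$ be a curve germ, not necessarily reduced, with local ring $\cO$ and maximal ideal $\mathfrak m$. Following \cite{ORS}, let $C^{[l\le l+j]}$ be the variety of pairs of ideals $I\supseteq J\supseteq\mathfrak mI$ of codimensions $l$ and $l+j$. For $j=0$ it is the punctual Hilbert scheme. Choose coordinates so that $L_x$ is not a branch of $C$, and put $n=C\cdot L_x$.

\begin{corollary}\label{cor:hilb}
We have
\begin{equation}\label{eq:ors}
\sum_{l,j\ge0}t^lu^jQ^{\binom j2}\,\#C^{[l\le l+j]}(k)=q^{-\delta(C)}\sum_{j=0}^nu^j\,\langle\bF(C,L_x),h_je_{n-j}\rangle.
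\end{equation}
Each count is a polynomial in $Q$ which depends only on the combinatorics of an embedded resolution. For a complex germ, the same polynomials are the Hodge--Deligne polynomials of the varieties $C^{[l\le l+j]}$, where $Q$ stands for that of the affine line. They depend only on the embedded topological type of the germ and on the multiplicities of its components.
\end{corollary}

\begin{proof}
Let $W=I/xI$. Then $\dim\soc W=\dim I/\mathfrak mI$. By \eqref{eq:socle} with $X=1$, the scalar product $\langle P_W,e_jh_{n-j}\rangle$ is $Q^{\binom j2}$ times the number of choices of $J$. So \eqref{eq:ors} follows from Proposition~\ref{prop:F}.

By Theorem~\ref{thm:main}, the right side is a rational function of $q$ and $t$ which does not change when $k$ is extended. Each count is thus a rational function of $Q$ with integer values at infinitely many integers, hence a polynomial. After extending $k$, we may run the recursion of Remark~\ref{rem:terminates} with a general $x$ at the start and a general $y$ at each step. The slope of a branch is then $m_\gamma/(\gamma\cdot L_x)$, so all the data are determined by the equisingularity class.

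Over $\mathbb C$, that class is equivalent to the embedded topological type. Spread out a complex germ and its resolution over a finitely generated ring. The varieties $C^{[l\le l+j]}$ then have polynomial count, and by Katz's theorem \cite{Ka} the counting polynomial is the Hodge--Deligne polynomial.
\end{proof}

\subsection{Link homology}

For a reduced complex germ, the conjecture of \cite{ORS} states that the left side of \eqref{eq:ors} is the Poincar\'e series of the triply graded Khovanov--Rozansky homology of the link, up to the monomial which normalises the gradings. Their variables $(q^2,t^2,a^2t)$ are our $(t,Q,u)$.

\begin{corollary}
The Oblomkov--Rasmussen--Shende conjecture holds for every complex germ whose link is a torus knot $T(a,b)$, or the $(d,dab+1)$-cable of $T(a,b)$.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:hilb}, we may take a branch with Newton pairs $(a,b),(1,d)$, where $d=1$ for a torus knot. Since $\varphi_{1,d}(e_1)=e_d$, we have $(1-t)\bF=\varphi_{a,b}(e_d)$. With $n=db$, the normalised Poincar\'e series of the knot is
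\[
\frac1{1-t}\sum_ju^j\langle\varphi_{a,b}(e_d),h_je_{n-j}\rangle.
\]
This was proved by Mellit \cite{Me2} for $d=1$, and by Caprau, Gonz\'alez, Hogancamp and Mazin \cite{CGHM} in general. Now compare with \eqref{eq:ors}.
\end{proof}

\subsection{Tiered trees}

Let $\bF_n$ be the function of $n$ distinct lines through the origin, all different from the axes. Theorem~\ref{thm:main} gives
\[
(1-t)^n\bF_n=\nabla e_1^n=(-D_1)^n\cdot1.
\]
We now regard $q$ and $t$ as independent variables. As in \cite{DILRV}, let $\mathsf{RTT}(1^{n-1})$ be the set of rooted fully tiered trees on $n$ vertices, and let $\mathsf{inv}$ count their inversions.

\begin{corollary}
We have
\[
(q-1)\log\sum_{n\ge0}\bF_n\big|_{t=0}\,\frac{U^n}{(q-1)^n\,n!}=\sum_{n\ge1}\frac{U^n}{n!}\sum_{T\in\mathsf{RTT}(1^{n-1})}q^{\mathsf{inv}(T)}\x^T.
\]
\end{corollary}

\begin{proof}
At $t=0$, the definition of $D_1$ gives
\[
-D_1h_n\Big[\frac X{1-q}\Big]=-\sum_{j=0}^nh_{n-j}\Big[\frac X{1-q}\Big]h_{j+1}[-X]=(1-q^{n+1})\,h_{n+1}\Big[\frac X{1-q}\Big].
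\]
Hence $\bF_n|_{t=0}=(q;q)_nh_n[X/(1-q)]=\Ht_{(n)}$. By \cite[Section~4]{DILRV}, the coefficient of $U^n/n!$ on the left is then $\Theta_{e_{1^{n-1}}}e_1|_{t=1}$, which is the stated sum over trees.
\end{proof}

Finally, \cite[Section~7]{DILRV} shows that $\langle\Theta_{e_{1^n}}e_1,e_{n+1}\rangle=\langle\nabla e_n,e_1^n\rangle$. By \eqref{eq:intro}, this polynomial equals
\[
(1-t)\,q^{\binom n2}\sum t^{\dim\cO/I_0},
\]
where the sum is over the chains of ideals $I_0\supsetneq I_1\supsetneq\dots\supsetneq I_n=xI_0$ of the curve $y^n=x^{n+1}$. So in this case the parameter $t$ records the codimension of an ideal, and $1/(qt)$ is the size of the field.

\end{document}
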